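\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hmarginratio=1:1]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\nn}{\mathfrak{n}}
\let\eps\varepsilon
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spec}{spec}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Gaps for the skew-shift]{Spectral gaps for the skew-shift Schr\"odinger operator}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the discrete Schr\"odinger operator with potential
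$2\lambda\cos(2\pi(x+ny+\binom n2\omega))$, whose spectrum has been conjectured to be an
interval. We disprove this conjecture. In particular, for almost every $\omega$ there are
arbitrarily small $\lambda>0$ for which the number of gaps exceeds any prescribed bound.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the shape of the spectrum of the skew-shift Schr\"odinger operator, which
acts in $\ell^2(\Z)$ by
\begin{equation}\label{eq:H}
 (H\psi)(n)=\psi(n+1)+\psi(n-1)+2\lambda\cos(2\pi\theta_n)\psi(n)\,,\qquad
 \theta_n=x+ny+\tbinom n2\omega\,.
\end{equation}
Here $\lambda>0$ and $\omega,x,y\in\R$. For irrational $\omega$ the spectrum does not depend
on $x$ and $y$. By a \emph{gap} we mean a bounded component of $\R\setminus\spec(H)$.

Without the quadratic term in $\theta_n$ one has the almost Mathieu operator, whose spectrum is
a Cantor set for irrational $y$~\cite{AJ}. The quadratic term is believed to make the operator
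behave like a random one. For irrational, or at least Diophantine, $\omega$ and for every
$\lambda>0$ it has been conjectured that the Lyapunov exponent is positive, that Anderson
localization holds, and that \emph{the spectrum has no gaps}; see~\cite[Chapter~15]{Bourgain}
and the discussions in~\cite{ABD,KL,Kruger}.

We show that the last of these conjectures is false. Gaps open when $\omega$ is close to a
rational number and $\lambda$ is in a suitable proportion to the error of approximation. The
precise statement is as follows.

\begin{theorem}\label{thm:main}
For every $J\in\N$ there is a $c_J>\sqrt2$ with the following property. For each compact
interval $I\subset(\sqrt2,c_J)$ there is a $\delta>0$ such that, if $p\in\Z$ and $q\in\N$ are
coprime and
\begin{equation}\label{eq:hyp}
 0<\Bigl|\omega-\frac pq\Bigr|<\frac{\delta}{q^2}\,,\qquad
 \frac{2\lambda}{\pi\sqrt q\,|\omega-p/q|}\in I\,,
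\end{equation}
then for all $x,y\in\R$ the spectrum of $H$ has at least $J$ gaps in $(2,\infty)$ and at least
$J$ gaps in $(-\infty,-2)$.
\end{theorem}

Since $\delta$ does not depend on $q$, the theorem applies to typical frequencies.

\begin{corollary}\label{cor:main}
The following statements hold.
\begin{enumerate}
 \item For every sufficiently small $\lambda>0$ there is an open interval of $\omega$ for which
 $\spec(H)$ has a gap.
 \item There is an $M$ such that, if infinitely many partial quotients of $\omega$ exceed $M$,
 then $\spec(H)$ has a gap for all $\lambda$ in a sequence of intervals accumulating at zero.
 \item If the partial quotients of $\omega$ are unbounded, and hence for almost every $\omega$,
 then for every $J$ there are arbitrarily small $\lambda>0$ for which $\spec(H)$ has at least
 $J$ gaps.
\end{enumerate}
\end{corollary}

The second statement covers, for instance, the quadratic irrationals $\sqrt{m^2+1}$ with $m$
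large. No Diophantine condition can therefore rescue the conjecture, unless it asks that the
partial quotients be small. Our constant $M$ is not explicit, and we do not decide whether gaps
occur for the golden mean or for large $\lambda$. Nor do our results bear on the conjectures
about the Lyapunov exponent and localization.

For comparison we collect the closest earlier results in a proposition. None of them is used
below.

\begin{proposition}\label{prop:known}
Let $\omega$ be irrational.
\begin{enumerate}
 \item If $\lambda>1$, then the Lyapunov exponent is at least $\log\lambda$ at every energy.
 \item If $\lambda$ is large, then Anderson localization holds outside a set of
 $(\omega,x,y)$ of small measure.
 \item If $\omega$ is Diophantine and $\lambda$ is large, then $\spec(H)$ contains intervals.
 \item If the potential is replaced by $f(\theta_n,y+n\omega)$ with a generic continuous
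 function $f$ on $\R^2/\Z^2$, then the spectrum is a Cantor set.
\end{enumerate}
\end{proposition}

The first statement follows from Herman's subharmonicity argument~\cite{Herman}, and the second
was proved by Bourgain, Goldstein and Schlag~\cite{BGS}. At small coupling much less is known;
see~\cite{Bourgain02,HLS,KL}.

The third statement is a theorem of Kr\"uger~\cite{Kruger}, and it is the main rigorous evidence
for the absence of gaps. The fourth is due to Avila, Bochi and Damanik~\cite{ABD}. They open
gaps by perturbing $f$ in the uniform norm, which gives no information about the cosine. To our
knowledge, no gap had been shown to exist for~\eqref{eq:H} at an irrational frequency.

Our starting point is an idea of Frank and Larson~\cite{FL}, who studied the potentials
$\lambda n^{-\alpha}\cos(\pi\omega n^\beta)$ with $1<\beta<2\alpha$. Such a potential acts on
solutions essentially only near the resonant points, where its local frequency matches the
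lattice. Elsewhere a summation by parts, in which the unknown solution is treated as a slowly
varying factor, gains the reciprocal of the distance to the resonance. In~\cite{FL} the decay
makes the resonant contributions summable. Here there is no decay, and we choose $\lambda$ so
that each resonance has an effect of order one. The same separation then reduces $H$, near the
energies $\pm2$, to distant copies of
\begin{equation}\label{eq:h}
 h_\vartheta=-\frac{d^2}{d\tau^2}+c\cos(\vartheta+\tau^2)\qquad\text{in }L^2(\R)\,,
\end{equation}
with a phase $\vartheta$ that changes from one resonance to the next. It remains to find
negative energies which the eigenvalues of $h_\vartheta$ avoid for \emph{every} $\vartheta$.

Section~\ref{sec:coord} introduces the coordinates in which the reduction takes place, and
Section~\ref{sec:sums} contains the exponential sum bounds that justify it. The
operator~\eqref{eq:h} is analyzed in Section~\ref{sec:model}, and the pieces are assembled in
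Section~\ref{sec:proof}.

\section{Rescaled coordinates}\label{sec:coord}

We write $e(t)=e^{2\pi it}$. Given coprime $p,q$ with $\omega\neq p/q$, set
\[
 \eps=\omega-\frac pq\,,\qquad \ell=(\pi|\eps|)^{-1/2}\,,\qquad
 c=\frac{2\lambda\ell^2}{\sqrt q}\,.
\]
Then~\eqref{eq:hyp} says that $q/\ell<\sqrt{\pi\delta}$ and $c\in I$. We work with
$A=\ell^2(2-H)$, so that energies above $2$ become negative. Explicitly,
\[
 (A\psi)(n)=-\ell^2\bigl(\psi(n+1)-2\psi(n)+\psi(n-1)\bigr)+w(n)\psi(n)\,,\qquad
 w(n)=-2\lambda\ell^2\cos(2\pi\theta_n)\,.
\]

The rational part of the phase is handled by the classical expansion in Gauss sums. With
$y_0=p(q-1)/(2q)$, the sequence $b_n=e(\binom n2p/q-ny_0)$ has period $q$. For fixed $d$, the
product $b_{n+d}\overline{b_n}$ is a constant multiple of $e(ndp/q)$, so its sum over a period
vanishes unless $q$ divides $d$. Hence all $q$ Fourier coefficients of $b$ have modulus
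$q^{-1/2}$. Since $e(\eps n^2/2)=e^{\pm i(n/\ell)^2}$, with the sign of $\eps$, we obtain
\begin{equation}\label{eq:modes}
 w(n)=c\,\re\sum_{m\bmod q}g_m\,e\bigl((\xi+m/q)n\bigr)\,e^{\pm i(n/\ell)^2}\,,
 \qquad |g_m|=1\,,\quad |\xi|\le\frac1{2q}\,,
\end{equation}
where $\xi\equiv y+y_0-\eps/2$ modulo $1/q$.

A translation by $n_0$ sites replaces $(x,y)$ by $(\theta_{n_0},y+n_0\omega)$, and therefore
$\xi$ by $\xi+n_0\eps$ modulo $1/q$. The resonant points are those at which this quantity
passes through zero. Note that a translation can always be chosen so that
\begin{equation}\label{eq:centre}
 \ell|\xi|\le \ell|\eps|=(\pi\ell)^{-1}\,.
\end{equation}

We use the variable $\tau=n/\ell$ and the measures
\[
 \mm=\ell^{-1}\sum_nw(n)\delta_{n/\ell}\,,\qquad \nn=\ell^{-1}\sum_n\delta_{n/\ell}\,.
\]
If $u$ is the piecewise linear function with $u(n/\ell)=\psi(n)$, then the difference equation
$A\psi=\mu\psi$ is equivalent to
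\begin{equation}\label{eq:ode}
 u''=(\mm-\mu\nn)u
\end{equation}
in the sense of distributions. All solutions will be real.

Call a sequence of parameters $(\lambda_k,\omega_k,p_k,q_k,x_k,y_k)$ \emph{admissible} if
$q_k/\ell_k\to0$ and $c_k$ converges to a limit, again denoted by $c$. In particular
$\ell_k\to\infty$. Convergence in $H^{-1}_{\rm loc}$ means norm convergence in the dual of
$H^1_0(-R,R)$ for every $R$. The bound
\begin{equation}\label{eq:riemann}
 \Bigl|\ell^{-1}\sum_nf(n/\ell)-\int f\,d\tau\Bigr|\le\ell^{-1}\|f'\|_{L^1}
\end{equation}
shows that $\nn_k\to1$ in this sense. The next lemma says that no stronger convergence of the
potentials is needed. Its proof uses quasi-derivatives, as in~\cite{SS}.

\begin{lemma}\label{lem:solutions}
Consider an admissible sequence for which $\mm_k\to U\in C(\R)$ in $H^{-1}_{\rm loc}$, and let
$\mu_k\to\mu$.
\begin{enumerate}
 \item Every solution of $-u''+Uu=\mu u$ is the limit, locally uniformly and in
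 $H^1_{\rm loc}$, of solutions $u_k$ of $u_k''=(\mm_k-\mu_k\nn_k)u_k$.
 \item If solutions $u_k$ of the latter equations are locally uniformly bounded, then a
 subsequence converges locally uniformly to a solution of $-u''+Uu=\mu u$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $W_k$ and $W$ be the primitives of $\mm_k-\mu_k\nn_k$ and $U-\mu$ which have mean zero on
$(-1,1)$. Then $W_k\to W$ in $L^2_{\rm loc}$. In terms of $z_k=u_k'-W_ku_k$ the equation reads
\[
 \begin{pmatrix}u_k\\z_k\end{pmatrix}'
 =\begin{pmatrix}W_k&1\\-W_k^2&-W_k\end{pmatrix}\begin{pmatrix}u_k\\z_k\end{pmatrix},
\]
and similarly for the limiting equation. The coefficient matrices converge in $L^1_{\rm loc}$.
By Gr\"onwall's inequality the fundamental matrices $\Phi^k$, normalized at $\tau=0$, converge
locally uniformly to the fundamental matrix $\Phi$ of the limit. Together with
$u_k'=W_ku_k+z_k$ this gives (1).

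For (2), write $u_k=u_k(0)\Phi^k_{11}+z_k(0)\Phi^k_{12}$. Since $\Phi_{12}$ does not vanish
identically, $z_k(0)$ is bounded, and we pass to a subsequence along which the initial data
converge.
\end{proof}

\section{Exponential sum bounds}\label{sec:sums}

We now identify the possible limits of the potentials. At a resonance one of the $q$ terms
in~\eqref{eq:modes} survives, and away from the resonances none does.

\begin{theorem}\label{thm:limit}
Every admissible sequence has a subsequence along which $\mm_k\to U$ in $H^{-1}_{\rm loc}$,
where either $U=0$ or
\begin{equation}\label{eq:chirp}
 U(\tau)=c\cos\bigl(\vartheta+(\tau-\tau_*)^2\bigr)\quad\text{for some }\vartheta,\tau_*\in\R\,.
\end{equation}
If $\ell_k\xi_k$ is bounded, then the limit is of the form~\eqref{eq:chirp}.
\end{theorem}

\begin{remark}
Up to a factor $\pi$, the number $\ell|\xi|$ is the distance in the variable $\tau$ from the
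origin to the nearest resonant point. Lemma~\ref{lem:one} below thus plays the role of the
Kuzmin--Landau type bounds in~\cite[Section~3]{FL}. Adding it up over the remaining modes would
cost a factor $\log q$. Lemma~\ref{lem:all} avoids this loss, which is why $\delta$ in
Theorem~\ref{thm:main} is independent of $q$.
\end{remark}

Fix $R\geq1$ and a real $f\in H^1_0(-R,R)$, extended by zero, and assume that $q\le\ell$.
Implicit constants in this section may depend on $R$. Put
\[
 G(n)=f(n/\ell)e^{\pm i(n/\ell)^2}\,,\qquad S(\eta)=\ell^{-1}\sum_nG(n)e(\eta n)\,.
\]
By~\eqref{eq:modes},
\begin{equation}\label{eq:pairing}
 \int f\,d\mm=c\,\re\sum_{m\bmod q}g_mS(\xi+m/q)\,.
\end{equation}
The derivative of $fe^{\pm i\tau^2}$ has $L^2$ norm $\lesssim\|f'\|_{L^2}$. Therefore the
differences $\nabla G(n)=G(n)-G(n-1)$ satisfy
\begin{equation}\label{eq:diff}
 \sum_n|\nabla G(n)|\lesssim\|f'\|_{L^2}\,,\qquad
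 \sum_n|\nabla G(n)|^2\lesssim\ell^{-1}\|f'\|_{L^2}^2\,.
\end{equation}

\begin{lemma}\label{lem:one}
If $0<|\eta|\le1/2$, then $|S(\eta)|\lesssim(\ell|\eta|)^{-1}\|f'\|_{L^2}$.
\end{lemma}

\begin{proof}
A summation by parts gives, for every real $\eta$,
\begin{equation}\label{eq:parts}
 (1-e(\eta))S(\eta)=D(\eta)\,,\qquad D(\eta)=\ell^{-1}\sum_n\nabla G(n)e(\eta n)\,.
\end{equation}
Now use $|1-e(\eta)|\ge4\dist(\eta,\Z)$ and the first bound in~\eqref{eq:diff}.
\end{proof}

Next we treat all modes but the nearest one together.

\begin{lemma}\label{lem:all}
If $|\xi|\le1/(2q)$, then
\[
 \sum_{m\bmod q,\ m\not\equiv0}|S(\xi+m/q)|\lesssim\frac q\ell\,\|f'\|_{L^2}\,.
\]
\end{lemma}

\begin{proof}
Each residue class modulo $q$ meets the support of $\nabla G$ in $\lesssim\ell/q$ points. By
Parseval's identity on $\Z/q\Z$, the Cauchy--Schwarz inequality and~\eqref{eq:diff},
\[
 \sum_{m\bmod q}|D(\xi+m/q)|^2
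 =\frac q{\ell^2}\sum_{r\bmod q}\Bigl|\sum_{n\equiv r}\nabla G(n)e(\xi n)\Bigr|^2
 \lesssim\ell^{-2}\|f'\|_{L^2}^2\,.
\]
For $1\le|m|\le q/2$ we have $\dist(\xi+m/q,\Z)\ge(|m|-\frac12)/q$, so that
$\sum_{m\not\equiv0}|1-e(\xi+m/q)|^{-2}\lesssim q^2$. The lemma follows from~\eqref{eq:parts}
and one more application of the Cauchy--Schwarz inequality.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:limit}]
By Lemma~\ref{lem:all}, the terms with $m\not\equiv0$ in~\eqref{eq:pairing} contribute
$o(1)\|f'\|_{L^2}$. Pass to a subsequence along which the sign of $\eps$ is constant, $g_0$
converges to some $g$, and either $\ell|\xi|\to\infty$ or $2\pi\ell\xi\to\eta_*\in\R$. In the
first case Lemma~\ref{lem:one} shows that $\mm_k\to0$. In the second
case~\eqref{eq:riemann} gives
\[
 S(\xi)=\int f(\tau)e^{i(\eta_*\tau\pm\tau^2)}\,d\tau+o(1)\|f'\|_{L^2}\,.
\]
Hence $\mm_k\to c\,\re\bigl(ge^{i(\eta_*\tau\pm\tau^2)}\bigr)$. Completing the square, and
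using that the cosine is even, we arrive at~\eqref{eq:chirp}.
\end{proof}

\section{Eigenvalue bounds for a single resonance}\label{sec:model}

Let $N_\vartheta(\mu)$ be the dimension of the spectral subspace of the
operator~\eqref{eq:h} for $(-\infty,\mu)$. The goal of this section is the following theorem.

\begin{theorem}\label{thm:model}
For every $J\in\N$ there is a $c_J>\sqrt2$ such that for each $c\in(\sqrt2,c_J)$ there are
non-empty open intervals $G_1,\dots,G_{J+1}\subset(-\infty,0)$ with
\[
 N_\vartheta(\mu)=2j\qquad\text{for all }\mu\in G_j\text{ and all }\vartheta\in\R\,.
\]
In particular, $G_j\cap\spec(h_\vartheta)=\emptyset$ for all $j$ and $\vartheta$.
\end{theorem}

\begin{remark}
Two comments on the mechanism:
\begin{enumerate}
 \item For large $|\tau|$ the oscillating potential acts like $-c^2/(8\tau^2)$, and $c=\sqrt2$
 corresponds to the constant in Hardy's inequality. Thresholds of this kind are classical in
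 oscillation theory~\cite{Willett,Wong}. Beyond the threshold an inverse square potential has a
 geometric sequence of eigenvalues; see, for example,~\cite{KS}.
 \item The position of this sequence depends on the boundary condition near the origin and on
 $\vartheta$. We shall show that moving a Dirichlet condition from $0$ to $3^{1/4}$ shifts it
 by more than any change of $\vartheta$ can. The interval $(-3^{1/4},3^{1/4})$ is just too
 short to carry a negative Dirichlet eigenvalue, and a bracketing argument finishes the proof.
\end{enumerate}
\end{remark}

Throughout this section $\sqrt2<c\le1.415$, and we write
\[
 V(\tau)=c\cos(\vartheta+\tau^2)\,,\qquad \nu=\Bigl(\frac{c^2}8-\frac14\Bigr)^{1/2},\qquad
 \tau_0=3^{1/4}=1.3160\ldots
\]
Implicit constants are independent of $c$ and $\vartheta$. If $F$ is analytic in the quadrant
$\{\re t\geq\sigma,\ \im t\ge0\}$ and tends to zero at infinity there, then for $m>0$ a
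rotation of the contour gives
\begin{equation}\label{eq:rot}
 \int_\sigma^\infty e^{imt}F(t)\,dt=ie^{im\sigma}\int_0^\infty e^{-mb}F(\sigma+ib)\,db\,.
\end{equation}
In particular,
\begin{equation}\label{eq:osc}
 \Bigl|\int_\sigma^\infty e^{imt}t^{-a}\,dt\Bigr|\le\frac1{m\sigma^a}
 \qquad\text{for }a,m,\sigma>0\,.
\end{equation}
We begin with a positive solution of a slightly modified equation.

\begin{lemma}\label{lem:outer}
The equation $\chi''=(V+\nu^2\tau^{-2})\chi$ has a positive solution
$\chi(\tau)=\tau^{1/2}Y(\tau^2)$ on $[\tau_0,\infty)$ such that
\begin{equation}\label{eq:outer}
 |\log Y(\sigma)|\le\frac{0.38}\sigma\quad(\sigma\ge\sqrt3)\,,\qquad
 \Bigl|\int_{\sqrt3}^\infty\log Y(\sigma)\,\frac{d\sigma}\sigma\Bigr|\le0.125\,,\qquad
 \frac{\chi'(\tau_0)}{\chi(\tau_0)}\ge-0.22\,.
\end{equation}
\end{lemma}

\begin{proof}
Let $\sigma=\tau^2$ and $\phi=\vartheta+\sigma$. The equation for $Y$ is
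$4(\sigma Y')'=(c\cos\phi+c^2/(8\sigma))Y$. For $P=4\sigma Y'/Y$ it becomes
\[
 P'=c\cos\phi+\frac{c^2}{8\sigma}-\frac{P^2}{4\sigma}\,.
\]
We substitute
\[
 P=c\sin\phi+Q\,,\qquad Q=\frac{c^2\sin2\phi}{16\sigma}+r\,,
\]
and find
\begin{equation}\label{eq:r}
 r'=\frac{c^2\sin2\phi}{16\sigma^2}-\frac{c^3(\cos\phi-\cos3\phi)}{64\sigma^2}
 -\frac{c\sin\phi}{2\sigma}\,r-\frac{Q^2}{4\sigma}\,.
\end{equation}

Consider the continuous functions $r$ on $[\sqrt3,\infty)$ with
$\|r\|=\sup\sigma^2|r(\sigma)|\le0.21$. For these, $|Q|\le1/(4\sigma)$. Let
$\mathcal Tr(\sigma)$ be minus the integral of the right side of~\eqref{eq:r} from $\sigma$ to
infinity. Using~\eqref{eq:osc} for the first two terms and absolute values for the others, we
get
\[
 \|\mathcal Tr\|\le\Bigl(\frac{c^2}{32}+\frac{c^3}{48}\Bigr)+\frac{0.21\,c}4+\frac1{128}
 \le0.122+0.075+0.008<0.21
\]
and
\[
 \|\mathcal Tr-\mathcal T\tilde r\|\le\Bigl(\frac c4+\frac1{24\sqrt3}\Bigr)\|r-\tilde r\|
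 \le\frac12\|r-\tilde r\|\,.
\]
So $\mathcal T$ has a fixed point, which solves~\eqref{eq:r}. We define $Y$ by
\[
 \log Y(\sigma)=-\int_\sigma^\infty\frac{P(t)}{4t}\,dt
 =-\frac c4\int_\sigma^\infty\frac{\sin(\vartheta+t)}t\,dt+\rho(\sigma)\,.
\]
By~\eqref{eq:osc},
\[
 |\rho(\sigma)|\le\Bigl(\frac{c^2}{128}+\frac{0.21}8\Bigr)\sigma^{-2}\le0.042\,\sigma^{-2}\,.
\]
Thus $|\log Y|\le0.354\,\sigma^{-1}+0.042\,\sigma^{-2}$, which gives the first bound
in~\eqref{eq:outer}.

By~\eqref{eq:rot} we have $\sigma^{-1}\int_\sigma^\infty e^{it}t^{-1}\,dt=ie^{i\sigma}F(\sigma)$,
where $F(t)=t^{-1}\int_0^\infty e^{-b}(t+ib)^{-1}\,db$. This function satisfies $|F|\le1/3$ in
the quadrant with corner $\sqrt3$. Applying~\eqref{eq:rot} once more, we obtain
\[
 \Bigl|\int_{\sqrt3}^\infty\log Y\,\frac{d\sigma}\sigma\Bigr|
 \le\frac{0.354}3+\frac{0.042}6=0.125\,.
\]
Finally, $\chi'/\chi=(1+P)/(2\tau)$ and $P(\sqrt3)\ge-c-1/(4\sqrt3)\ge-1.56$, which gives the
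third bound.
\end{proof}

Continue $\chi$ to $[0,\tau_0]$ as a solution of $\chi''=V\chi$, in such a way that $\chi$ is
$C^1$ at $\tau_0$. We use $\chi$ to change variables. The essential point in the next lemma is
that the two numbers
\[
 s_-=\log\tau_0-0.18\,,\qquad s_+=\log\tau_0-0.16
\]
do not depend on $\vartheta$.

\begin{lemma}\label{lem:walls}
There are points $0<a_-<a_+<\tau_0$ and a bijection $s\colon[a_-,\infty)\to[s_-,\infty)$ such
that $\chi>0$ and $s'=\chi^{-2}$ on $[a_-,\infty)$, and $s(a_\pm)=s_\pm$. Moreover, for
$\tau\ge a_-$ with $\tau\neq\tau_0$,
\begin{equation}\label{eq:coeff}
 \chi^4=e^{2s}+O(1)\,,\qquad \chi^3(\chi''-V\chi)=\nu^2\bigl(1+O(e^{-2s})\bigr)\,.
\end{equation}
\end{lemma}

\begin{proof}
For $\tau\geq\tau_0$ define
\[
 s(\tau)=\log\tau-\frac12\int_{\tau^2}^\infty(Y^{-2}-1)\frac{d\sigma}\sigma\,.
\]
Then $s'=\chi^{-2}$ and $s=\log\tau+O(\tau^{-2})$. By~\eqref{eq:outer}, the quantity
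$z=-2\log Y$ satisfies $|z|\le0.76/\sigma\le0.44$, and so $0\le e^z-1-z\le0.6z^2$. In
\[
 s(\tau_0)-\log\tau_0=\int_{\sqrt3}^\infty\log Y\,\frac{d\sigma}\sigma
 -\frac12\int_{\sqrt3}^\infty(e^z-1-z)\frac{d\sigma}\sigma
\]
the subtracted term therefore lies between $0$ and $0.3\cdot0.76^2/6<0.03$. Hence
\begin{equation}\label{eq:s0}
 -0.155\le s(\tau_0)-\log\tau_0\le0.125\,.
\end{equation}
In particular, $s(\tau_0)>s_+$.

Extend $s$ to the left by $s'=\chi^{-2}$ for as long as $\tau\ge0$ and $\chi$ stays positive.
In this range $\chi''\le b^2\chi$ with $b=1.2$. The third bound in~\eqref{eq:outer} and
variation of constants give
\begin{equation}\label{eq:cosh}
 \chi(\tau_0-t)\le\chi(\tau_0)X(t)\,,\qquad X(t)=\cosh bt+\frac{0.22}b\sinh bt\,.
\end{equation}
If $\chi$ has a zero in $[0,\tau_0)$, then $s$ tends to $-\infty$ at the largest such zero.
Otherwise we use $\chi(\tau_0)^2\le\tau_0e^{0.44}\le2.05$ and $\coth(b\tau_0)\le1.1$ to get
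\[
 s(\tau_0)-s(0)\ge\frac1{2.05}\int_0^{\tau_0}\frac{dt}{X(t)^2}
 =\frac1{2.05\,(b\coth(b\tau_0)+0.22)}\ge\frac1{2.05\cdot1.54}>0.31\,.
\]
By~\eqref{eq:s0}, this implies $s(0)<\log\tau_0-0.185<s_-$. In both cases $s$ takes the values
$s_\pm$ at points $a_\pm\in(0,\tau_0)$.

For $\tau>\tau_0$ the left sides in~\eqref{eq:coeff} equal $\tau^2Y^4$ and $\nu^2Y^4$, and
$Y=1+O(\tau^{-2})$. On $[a_-,\tau_0)$ both $s$ and $\chi$ are bounded, by~\eqref{eq:s0}
and~\eqref{eq:cosh}, and $\chi''-V\chi=0$. This proves~\eqref{eq:coeff}.
\end{proof}

We can now count eigenvalues. The \emph{index} of a quadratic form is the maximal dimension of
a subspace on which it is negative definite. It can be computed on any form core.

\begin{proof}[Proof of Theorem~\ref{thm:model}]
We take $c_J$ so close to $\sqrt2$ that $\nu$ is sufficiently small in terms of $J$. Let
$s_*=(s_-+s_+)/2$, let $\gamma$ be Euler's constant, and for $1\le j\le J+1$ put
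\[
 G_j=\Bigl\{-\kappa^2:\ \kappa>0\,,\
 \Bigl|\log\kappa+\frac{j\pi}\nu-\log2+\gamma+s_*\Bigr|<0.005\Bigr\}\,.
\]
Fix $-\kappa^2\in G_j$, and note that $\kappa\le\nu^2$ when $\nu$ is small. The number
$N_\vartheta(-\kappa^2)$ is the index on $H^1(\R)$ of
\[
 \mathfrak q[u]=\int\bigl(u'^2+Vu^2+\kappa^2u^2\bigr)\,d\tau\,.
\]

Let $u\in H^1$ have compact support in $(a_-,\infty)$, and write $u(\tau)=\chi(\tau)f(s(\tau))$.
An integration by parts and $d\tau=\chi^2\,ds$ give
\[
 \mathfrak q[u]=\int\bigl(f'^2-\chi^3(\chi''-V\chi)f^2+\kappa^2\chi^4f^2\bigr)\,ds\,.
\]
We compare this with
\[
 \mathfrak b_{\nu,\kappa}[f]=\int\bigl(f'^2-\nu^2f^2+\kappa^2e^{2s}f^2\bigr)\,ds\,.
\]
Since $f(s)^2\le(s-s_-)\int f'^2$, we have $\int e^{-2s}f^2\lesssim\int f'^2$. Thus,
by~\eqref{eq:coeff} and $\kappa\le\nu^2$,
\[
 \bigl|\mathfrak q[u]-\mathfrak b_{\nu,\kappa}[f]\bigr|
 \lesssim\nu^2\int f'^2\,ds+\nu^4\int f^2\,ds\,.
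\]
Consequently there are $\nu_1,\nu_2=\nu(1+O(\nu^2))$ and
$\kappa_1,\kappa_2=\kappa(1+O(\nu^2))$, independent of $u$, such that
\begin{equation}\label{eq:sandwich}
 (1-C\nu^2)\,\mathfrak b_{\nu_1,\kappa_1}[f]\le\mathfrak q[u]
 \le(1+C\nu^2)\,\mathfrak b_{\nu_2,\kappa_2}[f]\,.
\end{equation}

The Euler--Lagrange equation of $\mathfrak b_{\nu_l,\kappa_l}$, $l=1,2$, has the decaying
solution $K_{i\nu_l}(\kappa_le^s)$, where $K$ is the modified Bessel function. By Sturm's
oscillation theorem, the index of this form on a half-line $(s_0,\infty)$ with a Dirichlet
condition is the number of zeros of that solution in $(s_0,\infty)$. By
Lemma~\ref{lem:bessel}, the $j$-th zero from the right is located at
\[
 s=-\frac{j\pi}{\nu_l}+\log2-\gamma-\log\kappa_l+O(\nu)
 =-\frac{j\pi}{\nu}+\log2-\gamma-\log\kappa+O(j\nu)\,.
\]
For small $\nu$ this is within $0.006$ of $s_*$, and so it lies in $(s_-,s_+)$. We conclude
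from~\eqref{eq:sandwich} that $\mathfrak q$ has index at least $j$ on $H^1_0(a_-,\infty)$ and
index at most $j-1$ on $H^1_0(a_+,\infty)$. As $V$ is even, the same holds on the reflected
half-lines.

Since $a_->0$, the first of these facts gives $N_\vartheta(-\kappa^2)\ge2j$. For the opposite
inequality we impose the two conditions $u(\pm a_+)=0$, which lowers the index by at most two
and splits the form into three parts. The part on $(-a_+,a_+)$ is positive, because
\[
 \frac{\pi^2}{4a_+^2}>\frac{\pi^2}{4\sqrt3}>1.42>c\,.
\]
Hence $N_\vartheta(-\kappa^2)\le2+2(j-1)=2j$. Finally, $N_\vartheta$ is finite and constant on
the open interval $G_j$, so this interval contains no spectrum.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

We use two standard facts about generalized eigenfunctions. For a discrete Schr\"odinger
operator with bounded potential, the energies that admit a non-zero polynomially bounded
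solution are dense in the spectrum~\cite[Section~7]{Kirsch}. For a continuum Schr\"odinger
operator with bounded potential, an energy that admits a non-zero bounded solution belongs to
the spectrum; this is Shnol's theorem~\cite[Section~2.4]{CFKS}.

Multiplication by $(-1)^n$ conjugates $-H$ to the operator with $x$ replaced by $x+1/2$. It
therefore suffices to find $J$ gaps of $H$ in $(2,\infty)$, that is, $J$ gaps of $A$ in
$(-\infty,0)$.

Let $c_J$ be as in Theorem~\ref{thm:model}, and suppose that no $\delta$ works for some compact
$I\subset(\sqrt2,c_J)$. Then there is an admissible sequence, with $c_k\to c\in I$, such that
each $A_k$ has fewer than $J$ gaps in $(-\infty,0)$. Choose $\mu_j\in G_j$ for
$1\le j\le J+1$, where $G_j$ are the intervals associated with $c$. Then
$\mu_1<\dots<\mu_{J+1}<0$.

We first claim that $\mu_j\notin\spec(A_k)$ for all large $k$. If not, then along a subsequence
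there are $\mu^{(k)}\to\mu_j$ and non-zero polynomially bounded solutions of
$A_k\psi_k=\mu^{(k)}\psi_k$. Let $n_k$ be a point at which $|\psi_k(n)|e^{-|n|/\ell_k^2}$ is
maximal. Translating by $n_k$ changes only $(x_k,y_k)$, so the sequence remains admissible.
After this translation and a normalization,
\[
 \psi_k(0)=1\,,\qquad |\psi_k(n)|\le e^{|n|/\ell_k^2}\quad\text{for all }n\,.
\]
By Theorem~\ref{thm:limit} and Lemma~\ref{lem:solutions}\,(2), a subsequence of the
interpolants converges to a solution of
\[
 -u''+Uu=\mu_ju\,,\qquad u(0)=1\,,\qquad |u|\le1\,.
\]
The case $U=0$ is impossible because $\mu_j<0$. Thus $U$ is of the form~\eqref{eq:chirp}, and
Shnol's theorem gives $\mu_j\in\spec(h_\vartheta)$. This contradicts Theorem~\ref{thm:model}
and proves the claim.

Next we show that there is spectrum between the points $\mu_j$. Translate each $A_k$ so
that~\eqref{eq:centre} holds, which does not change its spectrum. By Theorem~\ref{thm:limit} we
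may assume that $\mm_k\to U$ with $U$ of the form~\eqref{eq:chirp}. By
Theorem~\ref{thm:model}, the operator $-d^2/d\tau^2+U$ has an eigenvalue in each of the
intervals
\begin{equation}\label{eq:intervals}
 (-\infty,\mu_1)\,,\ (\mu_1,\mu_2)\,,\ \dots\,,\ (\mu_J,\mu_{J+1})\,.
\end{equation}
Let $\mu$ be one of these eigenvalues and $u\in H^1(\R)$ a corresponding eigenfunction.
Lemma~\ref{lem:solutions}\,(1) provides solutions of $A_k\psi_k=\mu\psi_k$ whose interpolants
converge to $u$ locally uniformly and in $H^1_{\rm loc}$.

Fix $\zeta\in C_c^\infty(-2,2)$ with $\zeta=1$ on $[-1,1]$. For $R\ge1$ set
$\zeta_n=\zeta(n/(R\ell_k))$ and $\varphi_k(n)=\zeta_n\psi_k(n)$. Then
\begin{align*}
 ((A_k-\mu)\varphi_k)(n)={}&-\ell_k^2(\zeta_{n+1}-\zeta_n)\bigl(\psi_k(n+1)-\psi_k(n-1)\bigr)\\
 &-\ell_k^2(\zeta_{n+1}-2\zeta_n+\zeta_{n-1})\psi_k(n-1)\,.
\end{align*}
The first and second differences of $\zeta_n$ are $O((R\ell_k)^{-1})$ and
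$O((R\ell_k)^{-2})$, respectively. Hence, with a constant depending only on $\zeta$,
\[
 \limsup_{k\to\infty}\dist(\mu,\spec(A_k))
 \le\limsup_{k\to\infty}\frac{\|(A_k-\mu)\varphi_k\|}{\|\varphi_k\|}
 \lesssim\frac{\|u\|_{H^1(\R)}}{R\,\|u\|_{L^2(-R,R)}}\,.
\]
Letting $R\to\infty$ shows that $\dist(\mu,\spec(A_k))\to0$.

For large $k$, the spectrum of $A_k$ therefore meets each interval in~\eqref{eq:intervals} and
contains none of the points $\mu_j$. So $\mu_1,\dots,\mu_J$ lie in $J$ distinct gaps contained
in $(-\infty,0)$. This contradicts the choice of the sequence, and Theorem~\ref{thm:main}
follows.\qed

\begin{proof}[Proof of Corollary~\ref{cor:main}]
Fix $J$, an interval $I$ with non-empty interior, and the corresponding $\delta$. For (1), take
$p/q=0/1$ and $\omega>0$ with $2\lambda/(\pi\omega)\in I$. Such $\omega$ are less than $\delta$
when $\lambda$ is small.

For (2) and (3), recall that the convergents of $\omega=[a_0;a_1,a_2,\dots]$ satisfy
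\[
 0<|\omega-p_n/q_n|<\frac1{a_{n+1}q_n^2}\,.
\]
Whenever $a_{n+1}>1/\delta$, Theorem~\ref{thm:main} applies to all $\lambda$ in the interval
$\frac\pi2\sqrt{q_n}\,|\omega-p_n/q_n|\,I$, and these intervals tend to zero as $n\to\infty$.
Taking $J=1$ and $M=1/\delta$ gives (2), and taking $J$ arbitrary gives (3).
\end{proof}

\appendix

\section{On the zeros of $K_{i\nu}$}

The following fact about Bessel functions is classical. We include its proof because we need
uniformity as $\nu\to0$.

\begin{lemma}\label{lem:bessel}
For small $\nu>0$, the positive zeros $z_1>z_2>\dots$ of $K_{i\nu}$ satisfy
\[
 \log z_j=-\frac{j\pi}\nu+\log2-\gamma+O(\nu)\,,
\]
where $\gamma$ is Euler's constant.
\end{lemma}

\begin{proof}
The function $F(s)=K_{i\nu}(e^s)$ solves $F''=(e^{2s}-\nu^2)F$ and tends to zero as
$s\to+\infty$. By convexity it has no zero with $e^s\ge\nu$.

For $0<z\le\nu$ we use the standard formulas~\cite[(10.25.2), (10.27.4)]{NIST}
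\[
 K_{i\nu}(z)=-\frac{\pi\,\im I_{i\nu}(z)}{\sinh\pi\nu}\,,\qquad
 I_{i\nu}(z)=\frac{(z/2)^{i\nu}}{\Gamma(1+i\nu)}
 \sum_{m\ge0}\frac{(z^2/4)^m}{m!\,(1+i\nu)\cdots(m+i\nu)}\,.
\]
The series equals $1+O(z^2)$, and its derivative with respect to $\log z$ is $O(z^2)$. Also
$\arg\Gamma(1+i\nu)=-\gamma\nu+O(\nu^2)$. Thus $I_{i\nu}(z)\neq0$ and
\[
 \arg I_{i\nu}(z)=\nu\bigl(\log(z/2)+\gamma\bigr)+O(\nu^2)\,.
\]
This argument is strictly increasing in $z$, and at $z=\nu$ it lies in $(-\pi,0)$. Hence $z_j$
is the point at which it equals $-j\pi$.
\end{proof}

\end{document}
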